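\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\Prob{\mathbb{P}}
\newcommand\eps{\varepsilon}
\newcommand\Lip{{\operatorname{Lip}}}
\newcommand\poly{\operatorname{poly}}
\newcommand\cell{\operatorname{cell}}
\newcommand\cL{\mathcal{L}}
\newcommand\cP{\mathcal{P}}

\begin{document}

\title[M\"obius and nilsequences: the exponent]{The M\"obius function is orthogonal to nilsequences with an exponent optimal in the dimension and polynomial in the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G/\Gamma$ be a nilmanifold of dimension $m$ with a filtration of degree $d$, let $g:\Z\to G$ be a polynomial sequence and let $F$ be a Lipschitz function on $G/\Gamma$. We prove that, uniformly in $g$,
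\[ \Big|\frac1N\sum_{n=1}^N\mu(n)F(g(n)\Gamma)\Big|\ll_{G/\Gamma,d}\|F\|_{\Lip}\,N^{-c/(md^8)}, \]
where $c>0$ is an absolute constant. There is no restriction on the step of $G$, and the order $1/m$ of the exponent is best possible. The arithmetic input is the recently established zero-free half-plane for Dirichlet $L$-functions. The new ingredient is a bilinear estimate, proved by an entropy argument which uses no equidistribution or factorisation theorem on nilmanifolds.

We deduce similar bounds for the Liouville and von Mangoldt functions.
\end{abstract}

\maketitle

\section{Introduction}

\textsc{Conventions.} We use the terminology of \cite{nilratner} for nilmanifolds, but need only a few elementary facts from that paper. They are listed in Appendix \ref{app}. We write $[N]:=\{1,\dots,N\}$ and $e(x):=e^{2\pi ix}$, and $\E$ denotes an average.

Green and Tao \cite[Theorem 1.1]{mobius} proved that the M\"obius function is strongly orthogonal to nilsequences. If $G/\Gamma$ has dimension $m$, a filtration of degree $d$ and a $Q$-rational Mal'cev basis, and if $F:G/\Gamma\to[-1,1]$ is Lipschitz, their bound is
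\begin{equation}\label{gt}
|\E_{n\in[N]}\mu(n)F(g(n)\Gamma)|\ll_{m,d,A}Q^{O_{m,d,A}(1)}(1+\|F\|_\Lip)\log^{-A}N
\end{equation}
for every polynomial sequence $g$. The case of a linear phase is due to Davenport \cite{davenport}. The estimate has since been extended to intervals of length $N^{3/5+\eps}$, again with a logarithmic saving \cite{mstt,mpptw}.

The logarithm in \eqref{gt} comes from the zeros of $L$-functions, and Green and Tao remarked that on GRH their argument saves a power $N^{-\sigma}$, with $\sigma$ depending on $m$ and $d$. Any fixed zero-free half-plane serves equally well, and one is now available.

\begin{theorem}[{\cite{qrh}}]\label{qrh}
No Dirichlet $L$-function has a zero with $\operatorname{Re}s>7/8$.
\end{theorem}

Baker and Harman \cite{baker-harman} showed that if all Dirichlet $L$-functions are zero-free in $\operatorname{Re}s>a$, where $3/5\leq a<1$, then $\sum_{n\leq Y}\mu(n)e(\theta n)\ll_\eps Y^{(1+a)/2+\eps}$ uniformly in $\theta$. Hence
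\begin{equation}\label{linear}
\sup_{\theta\in\R}\Big|\sum_{n\leq Y}\mu(n)e(\theta n)\Big|\ll Y^{16/17}.
\end{equation}

What remains is to find the size of $\sigma$. For polynomial phases, Vinogradov's mean value theorem \cite{wooley,bdg} leads to an exponent of order $1/d^2$. Exponents of this quality are also known for ergodic averages along certain Diophantine nilflows \cite{flaminio-forni}.

For general nilmanifolds much more is lost. The proof of \eqref{gt} rests on a factorisation theorem, whose exponents were shown by Tao and Ter\"av\"ainen \cite{tao-teravainen} to be at most exponential in a power of $m$. Leng \cite{leng} showed by an example that an exponential loss in that theorem is unavoidable. He also proved a substitute with exponents $O_d(m^{O_d(1)})$, which is applied once for each step of $G$. We know of no earlier bound for the sum in \eqref{gt}, on general nilmanifolds, in which $1/\sigma$ is linear in the dimension or polynomial in the step. Here we obtain both at once.

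\begin{theorem}[Main Theorem]\label{main}
Let $G/\Gamma$ be a nilmanifold of dimension $m\geq1$, with a filtration\footnote{Thus $G=G_0=G_1\supseteq G_2\supseteq\dots\supseteq G_{d+1}=\{\mathrm{id}\}$ and $[G_i,G_j]\subseteq G_{i+j}$.} $G_\bullet$ of degree $d\geq1$ and a $Q$-rational Mal'cev basis adapted to $G_\bullet$, where $Q\geq2$. Let $g\in\poly(\Z,G_\bullet)$, and let $F:G/\Gamma\to[-1,1]$ be Lipschitz for the metric defined by this basis. Then for all $N\geq1$,
\[ |\E_{n\in[N]}\mu(n)F(g(n)\Gamma)|\ll_{m,d}Q^{O_{m,d}(1)}(1+\|F\|_\Lip)N^{-\sigma}, \]
where
\[ \sigma:=\frac{1}{10^6\,m\,(2d+1)^8}. \]
\end{theorem}

\noindent\emph{Remarks.} The theorem is false for any $\sigma>1/m$, even for rotations on a torus. We do not claim that the power $d^8$ is optimal, and we have not been able to reduce it to $d^2$. Both points are discussed in \S\ref{remarks}.

Theorem \ref{qrh}, which is at present a preprint, is used only through \eqref{linear}. An input of this kind is necessary, since the case $F=1$ of Theorem \ref{main} implies a zero-free half-plane for $\zeta$. Our main tool, Proposition \ref{bilinear}, is independent of it.

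Several ideas in the proof have antecedents. We find a scale at which a mutual information is small by the pigeonhole principle, as in Tao's entropy decrement argument \cite{tao-chowla}. The conditional independence of information at two different primes is familiar from measure rigidity \cite{rudolph,einsiedler-katok}. Sampling along pairwise independent points, and using a few known values to select from a short list of candidates, are standard in list decoding; see for instance \cite{stv}.

\section{Reducing to a bilinear estimate}\label{reduce}

From now on implied constants may depend on $m$ and $d$. Put
\[ D:=m(2d+1)^8,\qquad K:=\lfloor N^{1/(24000D)}\rfloor,\qquad f(n):=F(g(n)\Gamma). \]
After dividing by $1+\|F\|_\Lip$ we may assume that $F$ is bounded by $1$ and has Lipschitz constant at most $1$.

If Theorem \ref{main} were false, there would be a sequence of examples, the $j$th of which has correlation exceeding $jQ^jN^{-\sigma}$. Since the correlation is at most $1$, along this sequence we would have
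\begin{equation}\label{asymp}
K\to\infty,\qquad Q=K^{o(1)}.
\end{equation}
We therefore assume \eqref{asymp}, and show that the correlation is eventually at most $N^{-\sigma}$. All estimates will be uniform in $F$ and $g$. In particular they apply to the dilates $f(r\,\cdot)$ for integers $r$.

The heart of the paper is the following statement, proved in \S\ref{core}.

\begin{proposition}[Bilinear estimate]\label{bilinear}
Let $X,Y\geq K^{200D}$ be integers, with $Y$ prime. Suppose that $b:\{0,\dots,Y-1\}\to[-1,1]$ satisfies $|\E_y b(y)e(\theta y)|\leq K^{-200D}$ for all $\theta\in\R$. Then
\[ \E_{x\in[X]}\big|\E_{0\leq y<Y}\,b(y)f(xy)\big|^2\ll K^{-1/4}. \]
\end{proposition}

Two lemmas are needed both to prove this and to deduce the theorem from it. The first contains everything we use about nilmanifolds.

Let $X_1,\dots,X_m$ be the Mal'cev basis, let $\psi=(\psi_1,\dots,\psi_m)$ be the coordinate map, and let $d_i$ be the largest $j$ with $X_i\in\log G_j$. Write $\cP$ for the set of maps $h:\R^7\to G$ such that each $\psi_i\circ h$ is a polynomial of degree at most $2d_i$. The sequence $g$ extends polynomially to $\R$, and $\xi\mapsto g(l_1(\xi)l_2(\xi))$ lies in $\cP$ for any affine forms $l_1,l_2$.

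Given a box $B=\prod_{i=1}^7[-T_i,T_i]$, call a lattice $L\subset\R^7$ \emph{admissible} if it has a basis contained in $K^{-1}B$, in terms of which all points of $B$ have coordinates bounded by $K^{10}$.

\begin{lemma}[Cells]\label{cells}
For each admissible $L$ there is a map $\cell_L$ from $\cP$ to a set of size at most $K^{13D}$, such that the following hold whenever the lattices mentioned are admissible.
\begin{enumerate}
\item If $\cell_L(h)=\cell_L(h')$, then $|F(h(\xi)\Gamma)-F(h'(\xi)\Gamma)|\leq K^{-3}$ for all $\xi\in L\cap B$.
\item If $M$ is linear, $MB\subseteq O(1)B$ and $ML'\subseteq L$, then $\cell_L(h)$ determines $\cell_{L'}(h\circ M)$ up to $O(1)$ possibilities.
\item If $q$ is a positive integer and $qL\subseteq L'\subseteq L$, then $\cell_{L'}(h)$ determines $\cell_L(h)$ up to $O(q^D)$ possibilities.
\item If $L',L''\subseteq L$ have coprime indices and $L'\cap L''$ is admissible, then $\cell_{L'}(h)$ and $\cell_{L''}(h)$ together determine $\cell_L(h)$ up to $O(1)$ possibilities.
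\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app}.

The second lemma says that the mean of a nilsequence is hardly changed by restricting to the multiples of a prime, with very few exceptions. Call a map $\phi$ from $\Z$ to the unit ball of a Euclidean space \emph{tame} if there is a family of at most $K^{26D}$ arrays such that, for all integers $x_0,x_1,x_2$, the array
\begin{equation}\label{array}
\big(\phi(x_0+t_1x_1+t_2x_2+t_3)\big)_{|t_1|,|t_2|,|t_3|\leq K^7}
\end{equation}
is uniformly within $K^{-2}$ of a member of the family. Every dilate of $f$ is tame, by Lemma \ref{cells}(1) with $L=\Z^7$ and $B=[-K^7,K^7]^7$.

\begin{lemma}[Few exceptional primes]\label{down}
Let $\phi$ be tame and let $X\geq K^{27D}$. Then the product of the primes $q\leq2K$ for which
\[ \|\E_{x\leq X/q}\phi(qx)-\E_{x\leq X}\phi(x)\|>1/K \]
is at most $K^{27D}$. Here $x$ runs over positive integers.
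\end{lemma}

\begin{proof}
We may assume that $X$ is an integer. Call these primes exceptional, let $W$ be their product, and put $\bar\phi:=\E_{x\leq X}\phi(x)$ and $H:=K^6$. Choose $\theta_0,\theta_1\in[0,1)$ uniformly and independently, and set $z_t:=\lfloor X\{\theta_0+t\theta_1\}\rfloor$ for $t\in[H]$. The $z_t$ are pairwise independent and uniform on $\{0,\dots,X-1\}$. With $x_i:=\lfloor X\theta_i\rfloor$ we have
\[ z_t=x_0+tx_1-j_tX+s_t, \]
where $j_t:=\lfloor\theta_0+t\theta_1\rfloor$ and $s_t:=\lfloor\{X\theta_0\}+t\{X\theta_1\}\rfloor$.

For a prime $q\leq2K$ and $\eta=(\eta_0,\eta_1)\in(\Z/q\Z)^2$, let $z_t(\eta)$ be the least integer exceeding $z_t$ and congruent to $\eta_0+t\eta_1$, and put $E_q(\eta):=\E_{t\in[H]}\phi(z_t(\eta))$. Up to an error $O(q/H)$, the expectation of $E_q(\eta)$ is $\bar\phi$ if $\eta_1\neq0$, and is $\E_{x\leq X/q}\phi(qx)$ if $\eta=0$. Its variance is at most $1/H$, and there are $O(K^3)$ pairs $(q,\eta)$. By Chebyshev's inequality there is an event of probability at least $1/2$ on which, for every exceptional $q$,
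\begin{equation}\label{test}
\|E_q(0)-\bar\phi\|\geq\frac{3}{4K},\qquad \|E_q(\eta)-\bar\phi\|\leq\frac1{4K}\quad\text{whenever }\eta_1\neq0.
\end{equation}

Let $\Pi$ consist of the sequences $(j_t)$ and $(s_t)$, together with the member of the family approximating \eqref{array} for $x_2=X$. Each of the two sequences is determined by the position of a point relative to $O(H^2)$ lines in the plane, so has $O(H^4)$ possible values. Thus $\Pi$ takes at most $K^{26D+49}$ values.

Let $\xi\in(\Z/q\Z)^2$ be a guess for $(x_0,x_1)$ modulo $q$, and put $\eta=(x_0,x_1)-\xi$. Then $z_t(\eta)-z_t$ is the element of $[q]$ congruent to $j_tX-s_t-\xi_0-t\xi_1$. Hence $E_q(\eta)$ can be computed from $\Pi$ and $\xi$ to within $K^{-2}$. On the event \eqref{test}, the computed value is further than $1/(2K)$ from $\bar\phi$ for the correct guess, and for no guess with $\xi_1\not\equiv x_1$. So on this event $\Pi$ determines $x_1$ modulo $W$. Since $x_1$ is uniform on $\{0,\dots,X-1\}$, it follows that $1/2\leq K^{26D+49}(1/W+1/X)$. This gives the result, as $D>50$.
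\end{proof}

\emph{Proof that Proposition \ref{bilinear} implies Theorem \ref{main}.} Put $U:=K^{4000D}$. For $X,Y\geq U$ we claim that
\[ \sum_{x\leq X}\max_{Y'\leq Y}\Big|\sum_{y\leq Y'}\mu(y)f(xy)\Big|\ll K^{-1/16}XY. \]
With an acceptable error we may restrict $Y'$ to the multiples of $K^{-1/16}Y$. For each of these, apply Proposition \ref{bilinear} to $b=\mu1_{[1,Y']}$, with a prime in $(Y,2Y]$ in place of $Y$. Its hypothesis holds by \eqref{linear}. By Cauchy--Schwarz each $Y'$ contributes $O(K^{-1/8}XY)$, and the claim follows. Summing over dyadic ranges gives, for $U^2\leq N'\leq N$,
\begin{equation}\label{typeII}
\sum_{U<x\leq N'/U}\ \max_{Y'\leq N'/x}\Big|\sum_{y\leq Y'}\mu(y)f(xy)\Big|\ll K^{-1/16}N'\log N.
\end{equation}

Write $S(f,N'):=\frac1{N'}\sum_{n\leq N'}\mu(n)f(n)$. Let $\mu_1:=\mu1_{[1,U]}$ and $\mu_2:=\mu-\mu_1$. Vaughan's identity reads
\[ \mu=2\mu_1-\mu_1*\mu_1*1+\mu_2*(\mu_2*1). \]
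The function $\mu_2*1$ is supported on integers exceeding $U$, and is bounded by $K^{o(1)}$ on $[N]$. So \eqref{typeII} shows that, for $U^4\leq N'\leq N$,
\begin{equation}\label{typeI}
S(f,N')=-\sum_{u\leq U^2}\frac{\mu_1*\mu_1(u)}{u}\,\E_{x\leq N'/u}f(ux)+O(K^{-1/17}).
\end{equation}

Let $\E_q$ denote the average over primes $q\in(K,2K]$. For each $u$, Lemma \ref{down} shows that only $O(1)$ of these are exceptional for $f(u\,\cdot)$. Hence
\[ \E_{x\leq N'/u}f(ux)=\E_q\,\E_{x\leq N'/(qu)}f(qux)+O(K^{-1}\log K). \]
Using \eqref{typeI} for both $f$ and $f(q\,\cdot)$, we obtain
\[ S(f,N')=\E_q\,S(f(q\,\cdot),N'/q)+O(K^{-1/17})\qquad(2KU^4\leq N'\leq N). \]
Since $N\geq U^6$, we may iterate this $4000D$ times, starting from $N'=N$. Collecting terms according to the product $x$ of the primes, we get
\[ S(f,N)=\frac1N\sum_{U<x\ll U}a_x\sum_{y\leq N/x}\mu(y)f(xy)+O(K^{-1/17}), \]
where $0\leq a_x\ll\log^{4000D}K$. By \eqref{typeII}, $S(f,N)\ll K^{-1/17}\ll N^{-1/(408000D)}$. This is eventually less than $N^{-\sigma}$.\qed

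\section{The bilinear estimate: prediction at long range}\label{core}

We now prove Proposition \ref{bilinear}. Identify $\Z/Y\Z$ with $\{0,\dots,Y-1\}$. Fix $y'$ in this set and put
\[ \Phi(y):=\E_{x\in[X]}f(xy')f(xy)\qquad(0\leq y<Y). \]
On expanding the square, we see that it suffices to prove
\begin{equation}\label{goal}
\E_y\,b(y)\Phi(y)\ll K^{-1/4}.
\end{equation}

The plan is to show that the values of $\Phi$ on a very long random progression can be predicted from a single cell. This leaves too few possibilities for a correlation with $b$.

By Lemma \ref{down}, $\Phi$ is almost unchanged if $x$ is restricted to the multiples of a typical product of primes. So on a short progression $\Phi$ can be predicted from many different cells, one for each such product. Passing to a progression $q$ times as long appears to require a finer cell. However, we can arrange that two of these finer cells are nearly independent over a coarser one, and anything that both of them predict is then confined to a short list by the coarser cell. The values already predicted pick out the right member of the list. Thus the progression grows, while the number of cells does not.

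\emph{Random data.} Put
\[ \kappa:=1000D,\qquad P:=K^{1/\kappa},\qquad A:=\lfloor P\rfloor,\qquad J:=100D\kappa, \]
so that $P^J=K^{100D}$. Fix a prime $X_0\in[X/P^J,3X/P^J]$. Make the following choices uniformly at random, independently of one another:
\begin{itemize}
\item $w=(w_1,w_2,w_3,w_4)\in(\Z/Y\Z)^4$;
\item $x_0,x_1\in\{0,\dots,X_0-1\}$;
\item a sequence of $M_0$ distinct primes in $(P,2P]$, and for each prime $q$ in it a pair $r(q)\in\{0,\dots,q-1\}^2$.
\end{itemize}
Here $M_0$ is a large constant depending on $m$ and $d$. We write \emph{w.h.p.}\ for ``with probability $1-o(1)$''. Primes are always specified by their positions in the sequence. There are $O(1)$ ways of selecting positions, so a statement holding w.h.p.\ for each selection holds w.h.p.\ for all of them simultaneously.

\emph{Patterns.} Let $R$ be a product of at most $J$ of the primes. An \emph{$R$-pattern} is an array $z:[A]\times[A^2R]\times[K]\to[-1,1]$. On these we use the metric
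\begin{equation}\label{metric}
\rho(z,z'):=\E_{\alpha,\beta}\min\big(1,K^{1/4}\,\E_\gamma|z(\alpha,\beta,\gamma)-z'(\alpha,\beta,\gamma)|\big).
\end{equation}
The pattern to be predicted is
\[ Z_R(\alpha,\beta,\gamma):=\Phi(w_1+\alpha w_2+\beta R^{-1}w_3+\gamma w_4), \]
where the argument is computed in $\Z/Y\Z$.

\emph{Frames.} A \emph{frame} is a set $S$ of between $J-1$ and $J+\kappa$ of the primes, and $\pi_S$ denotes their product. We apply Lemma \ref{cells} with
\[ B:=[-K^6,K^6]^2\times[-K^3P^J,K^3P^J]^5. \]
For $u\in\Z^5$ define $h_u\in\cP$ by
\[ h_u(t_1,t_2,\ell):=g\big((x_0+t_1x_1+t_2X_0)\,(\ell\cdot u)\big)\qquad(\ell\in\R^5), \]
and for a lattice $L\subset\R^5$ put
\[ c_L(u):=\big(\cell_{\Z^2\times L}(h_u),\ \lfloor K^3u/Y\rfloor\big), \]
the integer part being taken coordinatewise. Let $\tilde w:=(w_1,w_2,w_3,w_4,Y)\in\Z^5$ and
\[ V_S:=c_{\pi_S\Z^5}(\tilde w). \]
The lattice here is admissible, because $P^{J-1}\leq\pi_S\ll KP^J$. For fixed primes and $x_0,x_1$, the variable $V_S$ takes at most $K^{14D}$ values.

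\begin{lemma}[Prediction at short range]\label{base}
Let $S$ be a frame with $|S|\geq J$. There is a $1$-pattern, depending only on $V_S$, the primes and $x_0,x_1$, which w.h.p.\ is within $o(1)$ of $Z_1$.
\end{lemma}

\begin{proof}
The entries of $Z_1$ are the values of $\Phi$ at the points
\begin{equation}\label{points}
y=(1,\alpha,\beta,\gamma,-j)\cdot\tilde w,\qquad j:=\lfloor(w_1+\alpha w_2+\beta w_3+\gamma w_4)/Y\rfloor\leq4K.
\end{equation}
Fix $w$ and a positive integer $a$. Consider the vector $\phi(x):=(f(axy')f(axy))_y$, indexed by these entries and given the normalised $\ell^2$ norm. Each of the two factors in the corresponding array \eqref{array} comes from an element of $\cP$ in the seven variables $t_1,t_2,t_3,\alpha,\beta,\gamma,j$. So $\phi$ is tame, by Lemma \ref{cells}(1) with $L=\Z^7$ and the box $[-K^7,K^7]^7$.

Now reveal the primes of $S$ one at a time. At each stage apply Lemma \ref{down} with length $X/a$, where $a$ is the product of the primes revealed so far. Only $O(1)$ primes in $(P,2P]$ are exceptional, so w.h.p.\ the next prime is not. Thus w.h.p.\ the function
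\[ \Phi_S(y):=\frac{\pi_S}{X}\sum_{x\leq X/\pi_S}f(\pi_Sxy')f(\pi_Sxy) \]
differs from $\Phi$ by $O(1/K)$, on average over the points \eqref{points}.

For $t\in[K^6]$ let $z_t$ be the least nonnegative residue of $x_0+tx_1$ modulo $X_0$. These are pairwise independent and uniform. Put
\[ \hat\Phi(y):=\frac{\pi_SX_0}{X}\,\E_{t\in[K^6]}\,1_{1\leq\pi_Sz_t\leq X}\,f(\pi_Sz_ty')f(\pi_Sz_ty). \]
Since $1<\pi_SX_0/X\ll K$, this has mean $\Phi_S(y)$ and variance $O(K^{-4})$ over the choice of $x_0,x_1$. Let $\hat Z(w)$ be the array of its values at the points \eqref{points}, truncated to $[-1,1]$. Then w.h.p.\ the entries of $\hat Z(w)$ and $Z_1$ differ by $O(1/K)$ on average.

For each value of $V_S$, fix one $w^*$ giving rise to it. Our prediction is $\hat Z(w^*)$. W.h.p., for all but a proportion $K^{-1/2}$ of the entries, $(w_1+\alpha w_2+\beta w_3+\gamma w_4)/Y$ is at least $1/K$ from an integer. For such an entry $w$ and $w^*$ give the same $j$ in \eqref{points}, by the second component of $V_S$. Moreover $z_t=x_0+tx_1+t_2X_0$ with $|t_2|\leq K^6$, and the point $(t,t_2,\pi_S(1,\alpha,\beta,\gamma,-j))$ lies in $B$. By Lemma \ref{cells}(1), these entries of $\hat Z(w)$ and $\hat Z(w^*)$ differ by $O(K^{-2})$. Hence $\rho(Z_1,\hat Z(w^*))\ll K^{-1/4}$ w.h.p.
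\end{proof}

\emph{Finer cells.} Until the end of Lemma \ref{extend}, regard the primes and $x_0,x_1$ as fixed. Let $R^*$ be a product of at most $J$ of the primes, let $q$ be one of its prime factors, and write $r=(r_1,r_2):=r(q)$. We also \emph{condition on the residue class of the integer $w_3$ modulo $R^*$}. All estimates are uniform in these data.

Define elements of $\Z/Y\Z$ by
\[ w_3':=q^{-1}w_3,\qquad w_1':=w_1-r_1w_3',\qquad w_2':=w_2-r_2w_3', \]
and put $u:=(w_1',w_2',w_3,w_4,Y)\in\Z^5$. The distribution of $u$ is the same for every value of $r$, so \emph{$u$ is independent of $r$}. As integers, $qw_3'=w_3+\nu Y$ with $0\leq\nu<q$, and $\nu$ is fixed by our conditioning. Set
\[ L:=\Z^5+\Z\,(0,0,1/q,0,\nu/q),\qquad U_S:=c_{\pi_SL}(u). \]
Again the lattices are admissible.

For $i=1,2$ we have $w_i=w_i'+(r_i/q)w_3+\lambda_iY$, where $\lambda_i\in r_i\nu/q+\Z$ and $|\lambda_i|\leq2$. Thus $\tilde w=Mu$ for a unipotent matrix $M$ with bounded entries, and given $r$ there are $O(1)$ possibilities for $M$. The lattice $M^{T}\Z^5$ is contained in $L$ with index $q$, so
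\[ qL\subseteq M^{T}\Z^5\subseteq L. \]
Since $h_{\tilde w}(t_1,t_2,\ell)=h_u(t_1,t_2,M^T\ell)$, Lemma \ref{cells}(2) shows that, up to $O(1)$ possibilities,
\begin{align}
&(U_S,r)\ \text{determines}\ V_S,\label{UV}\\
&(V_S,r)\ \text{determines}\ U_{S\cup\{q\}}\quad\text{if }q\notin S.\label{VU}
\end{align}

For a function $W$ of $u$, let $\iota(W)$ be the random variable which equals $-\log_P\Prob(W=a)$ on the event $W=a$. If $W'$ determines $W$ up to $O(P^s)$ possibilities, then w.h.p.
\begin{equation}\label{info}
\max(\iota(W),\iota(W'))\leq\iota(W,W')\leq\iota(W')+s+o(1).
\end{equation}
Indeed, given $W'$, the values of $W$ with conditional probability below $P^{-s}/\log P$ have total probability $O(1/\log P)$.

For $q\notin S$ define the information lost by adjoining $q$ to be
\[ \Delta(S):=\iota(U_S)-\iota(U_{S\cup\{q\}}). \]
By parts (2) and (3) of Lemma \ref{cells}, w.h.p.
\begin{equation}\label{range}
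-o(1)\leq\Delta(S)\leq D+o(1).
\end{equation}

Let $q'\neq q$ be another of the primes. Let $S_0$ be a frame containing neither, with $|S_0|\leq J+\kappa-2$. Write
\[ S:=S_0\cup\{q'\},\qquad S':=S_0\cup\{q\},\qquad C:=U_{S_0\cup\{q,q'\}}, \]
and consider
\[ I:=\iota(U_S,C)+\iota(U_{S'},C)-\iota(U_S,U_{S'},C)-\iota(C). \]
Thus $P^I$ is the ratio of the joint probability of $(U_S,U_{S'})$ to the product of its marginals, all conditional on $C$. The expectation of $P^{-I}$ is at most $1$, so $I\geq-o(1)$ w.h.p.

By Lemma \ref{cells}(2), up to $O(1)$ possibilities, $U_{S_0}$ determines each of $U_S$ and $U_{S'}$, and each of these determines $C$. By Lemma \ref{cells}(4), the pair $(U_S,U_{S'})$ determines $U_{S_0}$ in the same sense. So \eqref{info} gives $I=\iota(U_S)+\iota(U_{S'})-\iota(U_{S_0})-\iota(C)+o(1)$ w.h.p. In other words, w.h.p.
\begin{equation}\label{second}
\Delta(S)-\Delta(S_0)=I+o(1)\geq-o(1).
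\end{equation}

\begin{lemma}[Extending the range]\label{extend}
In this situation, let $R$ divide $R^*/q$. Let $\cL(V_S)$ and $\cL'(V_{S'})$ be lists of $O(1)$ $R$-patterns, assigned by rules which do not depend on $r$, and let $\theta_0=o(1)$. Then there is a list $\cL^+(V_S,r)$ of $O(1)$ $Rq$-patterns for which the following implication holds w.h.p. If
\begin{equation}\label{hyp}
\rho(Z_R,\cL(V_S))\leq\theta_0,\quad\rho(Z_R,\cL'(V_{S'}))\leq\theta_0,\quad\Delta(S)-\Delta(S_0)\leq\tfrac1{120},
\end{equation}
then $\rho(Z_{Rq},\cL^+(V_S,r))=o(1)$.
\end{lemma}

\begin{proof}
Put $\theta:=\theta_0+1/\log P$. Consider the $Rq$-pattern
\[ Z(\alpha,\beta,\gamma):=\Phi(w_1'+\alpha w_2'+\beta R^{-1}w_3'+\gamma w_4), \]
which is a function of $u$ alone. With $s_\alpha:=R(r_1+\alpha r_2)$ we have
\begin{equation}\label{shift}
Z_R(\alpha,\beta,\gamma)=Z(\alpha,s_\alpha+q\beta,\gamma),\qquad Z_{Rq}(\alpha,\beta,\gamma)=Z(\alpha,s_\alpha+\beta,\gamma)
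\end{equation}
whenever the indices are in range. Since $s_\alpha\ll ARq$, this excludes only a proportion $O(1/A)$ of the pairs $(\alpha,\beta)$.

Define $\rho_r$ on $Rq$-patterns as in \eqref{metric}, but averaging only over pairs with $\beta\equiv s_\alpha\pmod q$. As $A<q$ and $q\nmid R$, the residues $s_\alpha$ are pairwise independent and uniform. So for any fixed patterns $z,z'$,
\begin{equation}\label{sample}
\Prob_r\big(|\rho_r(z,z')-\rho(z,z')|>\theta\big)\leq\frac1{A\theta^2}\leq P^{-1+o(1)}.
\end{equation}

Use the first identity in \eqref{shift} to transplant the members of $\cL(V_S)$ to the pairs with $\beta\equiv s_\alpha$, and fill the other entries with zeros. This gives a list $\cL_0(V_S,r)$ of $O(1)$ $Rq$-patterns such that, under \eqref{hyp},
\begin{equation}\label{known}
\rho_r(Z,\cL_0(V_S,r))\leq\theta.
\end{equation}

\emph{Step 1: a list depending on a finer cell.} By \eqref{UV}, $\cL_0(V_S,r)$ is contained in a list $\cL_1(U_S,r)$ of size $O(1)$. Given $U_S$, call a pattern $z$ \emph{popular} if $\rho_r(z,\cL_1(U_S,r))\leq\theta$ for a proportion at least $1/\log P$ of all $r$. Since $r$ is independent of $u$, the probability that \eqref{known} holds while $Z$ is not popular is at most $1/\log P$.

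There cannot be $\lceil\log^2P\rceil$ popular patterns with mutual $\rho$-distances exceeding $3\theta$. If there were, then by \eqref{sample} their mutual $\rho_r$-distances would exceed $2\theta$ with probability $1-P^{-1+o(1)}$, and in that case only $O(1)$ of them can be within $\theta$ of $\cL_1(U_S,r)$. The expected number within $\theta$ would thus be $O(1)$, whereas popularity makes it at least $\log P$.

A maximal $3\theta$-separated set of popular patterns is therefore a list $\cL_2(U_S)$ of size at most $\log^2P$. Construct $\cL_2'(U_{S'})$ from $\cL'$ in the same way. Then w.h.p.\ \eqref{hyp} implies that $Z$ is within $3\theta$ of both lists, in the metric $\rho$.

\emph{Step 2: a list depending on the coarser cell.} Given $C$, define a measure on patterns by
\[ \tau_C(E):=\E\big(|E\cap\cL_2(U_S)|\ \big|\ C\big). \]
Its total mass is at most $\log^2P$. Call $z$ \emph{heavy} if the closed ball of radius $6\theta$ about $z$ has measure at least $P^{-1/50}$. A maximal $12\theta$-separated set of heavy patterns is a list $\cL_3(C)$ of size at most $P^{1/50}\log^2P$.

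Consider the event that some member of $\cL_2'(U_{S'})$ is not heavy but is within $6\theta$ of $\cL_2(U_S)$. If $U_S$ and $U_{S'}$ were conditionally independent given $C$, this would have probability at most $P^{-1/50}\log^2P$. Its intersection with the event $I\leq1/100$ therefore has probability at most $P^{1/100-1/50}\log^2P=o(1)$. By \eqref{second} and Step 1, w.h.p.\ \eqref{hyp} implies that $Z$ is within $3\theta$ of a heavy pattern, and hence that
\begin{equation}\label{coarse}
\rho(Z,\cL_3(C))\leq15\theta.
\end{equation}

\emph{Step 3: selecting from the list.} Both $Z$ and $\cL_3(C)$ are functions of $u$, and so are independent of $r$. By \eqref{sample} and the union bound, w.h.p.
\begin{equation}\label{accurate}
|\rho_r(Z,z)-\rho(Z,z)|\leq\theta\qquad\text{for all }z\in\cL_3(C).
\end{equation}
By \eqref{VU}, only $O(1)$ values $c$ of $C$ are compatible with $(V_S,r)$. For each such $c$ with $\cL_3(c)$ nonempty, and each $z_0\in\cL_0(V_S,r)$, choose a member of $\cL_3(c)$ nearest to $z_0$ in $\rho_r$. This produces $O(1)$ patterns, depending only on $(V_S,r)$.

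Suppose that \eqref{known}, \eqref{coarse} and \eqref{accurate} hold. Take $c=C$, and take $z_0$ with $\rho_r(Z,z_0)\leq\theta$. Some member of $\cL_3(C)$ is within $17\theta$ of $z_0$ in $\rho_r$. Hence the chosen pattern $z$ satisfies $\rho_r(Z,z)\leq18\theta$, and so $\rho(Z,z)\leq19\theta$. Shifting the chosen patterns according to the second identity in \eqref{shift}, we obtain the list $\cL^+(V_S,r)$.
\end{proof}

We wish to apply this lemma at least $J/2$ times. Each application uses two frames, and we need the last condition in \eqref{hyp} for all the frames that arise. Ramsey's theorem will supply this.

\emph{Iterating the extension.} A \emph{configuration} consists of an integer $0\leq i<\kappa$, a subsequence
\[ q_1,q_1',q_2,q_2',\dots,q_J,q_J',p_1,\dots,p_i \]
of our sequence of primes, and a set $\mathcal J\subseteq[J]$ with $|\mathcal J|\geq J/2$. For $0\leq j\leq J$ put
\[ R_j^*:=q_1\cdots q_j,\qquad R_j:=\prod_{l\leq j,\ l\in\mathcal J}q_l. \]
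A \emph{$j$-frame} consists of $q_1',\dots,q_j'$, one of $q_l,q_l'$ for each $l>j$, and $p_1,\dots,p_i$. Write $\Delta_j$ for the function $\Delta$ defined with $q=q_j$ and $R^*=R_j^*$. Call the configuration \emph{good} if
\[ \Delta_j(S)-\Delta_j(S\setminus\{q_j'\})\leq\tfrac1{120}\qquad\text{for all }j\in\mathcal J\text{ and all $j$-frames }S. \]

To each $j$-frame $S$ we attach a list of $O(1)$ $R_j$-patterns. It will depend on $w$ only through $V_S$ and the class of $w_3$ modulo $R_j^*$, and otherwise only on the primes, on $x_0,x_1$ and on $r(q_1),\dots,r(q_j)$.

For $j=0$ use Lemma \ref{base}. For $j\geq1$, both $S$ and $S':=(S\setminus\{q_j'\})\cup\{q_j\}$ are $(j-1)$-frames. If $j\notin\mathcal J$, keep the list already attached to $S$. If $j\in\mathcal J$, fix $r(q_1),\dots,r(q_{j-1})$ and apply Lemma \ref{extend} to the lists attached to $S$ and $S'$, with $q=q_j$, $q'=q_j'$, $R=R_{j-1}$ and $R^*=R_j^*$.

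There is just one $J$-frame, and we call its list the \emph{final list}. The construction has $O(1)$ steps, and there are $O(1)$ configurations. By induction on $j$, w.h.p.
\begin{equation}\label{predicted}
\text{in every good configuration, $Z_{R_J}$ is within $o(1)$ of the final list.}
\end{equation}

\begin{lemma}\label{ramsey}
If $M_0$ is large enough, then w.h.p.\ there is a good configuration.
\end{lemma}

\begin{proof}
Fix an outcome for which all instances of \eqref{range} and \eqref{second} hold. Let $j\in[J]$ and $0\leq i\leq\kappa$. Take any subsequence of the primes of length $(2j-1)+(J-j+i)$. Name its first $2j-1$ terms $q_1,q_1',\dots,q_{j-1},q_{j-1}',q_j$, and let $T$ be the set of the remaining terms. Give the subsequence the colour
\[ \tfrac1{1000}\big\lfloor1000\,\Delta_j(\{q_1',\dots,q_{j-1}'\}\cup T)\big\rfloor. \]
By \eqref{range} there are $O(1)$ colours. Applying Ramsey's theorem once for each pair $(j,i)$, we find a subsequence $q_1,q_1',\dots,q_J,q_J',p_1,\dots,p_\kappa$ on which each of these colourings is constant, with value $\delta_{j,i}$ say.

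Let $i<\kappa$, and retain only $p_1,\dots,p_i$ of the last $\kappa$ primes. For every $j$-frame $S$, the quantity $\Delta_j(S)-\Delta_j(S\setminus\{q_j'\})$ is then at most
\[ \omega_{j,i}:=\delta_{j,i+1}-\delta_{j,i}+\tfrac1{1000}. \]
Since $\omega_{j,i}$ is a multiple of $1/1000$, \eqref{second} shows that $\omega_{j,i}\geq0$. The sum over $i$ telescopes, so by \eqref{range}
\[ \E_{0\leq i<\kappa}\,\omega_{j,i}\leq\frac{D+1}{\kappa}+\frac1{1000}\leq\frac3{1000} \]
for each $j$. Hence there is an $i$ with $\E_{j\in[J]}\omega_{j,i}\leq3/1000$. For this $i$, at least half of the $j$ satisfy $\omega_{j,i}\leq6/1000<1/120$. Take $\mathcal J$ to be the set of these $j$.
\end{proof}

\emph{Proof of \eqref{goal}.} Consider any configuration, and write $R:=R_J$ and $R^*:=R_J^*$. Then $R\geq K^{50D}$ and $R^*\ll K^{100D}$. Put
\[ y_{\alpha\beta}:=w_1+\alpha w_2+\beta R^{-1}w_3. \]
We claim that w.h.p.\ every pattern $z$ in the final list satisfies
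\begin{equation}\label{uncorrelated}
\E_{\alpha,\beta}\big|\E_\gamma\,b(y_{\alpha\beta}+\gamma w_4)z(\alpha,\beta,\gamma)\big|^2\leq2/K.
\end{equation}

Condition on all the data other than $w$, and on the class of $w_3$ modulo $R^*$. The final list is then drawn from a fixed set of $O(K^{14D})$ patterns. Fix $z$ in this set and expand the square in \eqref{uncorrelated}. The terms with $\gamma=\gamma'$ contribute at most $1/K$. For given $\alpha$ and $\gamma\neq\gamma'$, the corresponding term is
\[ T:=\E_\beta\,b(y_{\alpha\beta}+\gamma w_4)\,b(y_{\alpha\beta}+\gamma'w_4)\,z(\alpha,\beta,\gamma)\,z(\alpha,\beta,\gamma'). \]
Squaring once more gives
\[ \E_wT^2\leq\frac1R+\max_{\beta\neq\beta'}\big|\E_w\,b(v)b(v+s)b(v+s')b(v+s+s')\big|, \]
where $v:=y_{\alpha\beta}+\gamma w_4$, $s:=(\beta'-\beta)R^{-1}w_3$ and $s':=(\gamma'-\gamma)w_4$.

These three variables are independent. Both $v$ and $s'$ are uniform on $\Z/Y\Z$, and $s$ is uniform on a set of density $\gg K^{-100D}$. For fixed $v$, the matrix $(b(v+s+s'))_{s,s'}$ has operator norm at most $K^{-200D}Y$, by the hypothesis on $b$. So the maximum above is $O(K^{-150D})$, and $\E_wT^2\ll K^{-50D}$. By Cauchy--Schwarz and Markov's inequality, \eqref{uncorrelated} fails for this $z$ with probability $O(K^{2-50D})$. The union bound proves the claim.

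Next remove the conditioning on $w_3$. For each $(\alpha,\beta)$, the points $y_{\alpha\beta}+\gamma w_4$ with $\gamma\in[K]$ are pairwise independent and uniform. By the inequalities of Chebyshev and Markov, w.h.p.\ we have
\begin{equation}\label{global}
\big|\E_\gamma\,b(y_{\alpha\beta}+\gamma w_4)Z_R(\alpha,\beta,\gamma)-\E_y\,b(y)\Phi(y)\big|\leq K^{-1/4}
\end{equation}
for all but a proportion $o(1)$ of the pairs $(\alpha,\beta)$.

Choose an outcome for which these statements hold for all configurations, and for which \eqref{predicted} and the conclusion of Lemma \ref{ramsey} hold. Take a good configuration, and a pattern $z$ in its final list with $\rho(Z_R,z)=o(1)$. By \eqref{metric} and \eqref{uncorrelated}, all but a proportion $o(1)$ of the pairs $(\alpha,\beta)$ satisfy both
\[ \E_\gamma|Z_R(\alpha,\beta,\gamma)-z(\alpha,\beta,\gamma)|\leq K^{-1/4} \]
and
\[ \big|\E_\gamma\,b(y_{\alpha\beta}+\gamma w_4)z(\alpha,\beta,\gamma)\big|\leq K^{-1/4}. \]
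Some such pair also satisfies \eqref{global}, and therefore $|\E_y\,b(y)\Phi(y)|\leq3K^{-1/4}$. This proves Proposition \ref{bilinear}, and with it Theorem \ref{main}.\qed

\section{Remarks on the exponent}\label{remarks}

\begin{proposition}
For every $m\geq1$, Theorem \ref{main} becomes false if $\sigma$ is replaced by a number greater than $1/m$, even when $d=1$ and $G/\Gamma=\R^m/\Z^m$.
\end{proposition}

\begin{proof}
Let $L:=\lceil N^{1/m}\rceil$ and $g(n):=(n/L,n/L^2,\dots,n/L^m)$. If $n,n'\in[N]$ are distinct, there is an $i\in[m]$ such that $n-n'$ is divisible by $L^{i-1}$ but not by $L^i$. The $i$th coordinates of $g(n)$ and $g(n')$ then differ by at least $1/L$ modulo $1$. Hence there is a function $F:\R^m/\Z^m\to[-1,1]$, with Lipschitz constant at most $2L$, such that $F(g(n))=\mu(n)$ for all $n\in[N]$. Its correlation with $\mu$ tends to $6/\pi^2$, while $\|F\|_\Lip\ll N^{1/m}$.
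\end{proof}

For each fixed $d$, the best exponent therefore has exact order $1/m$.

The dependence on $d$ is not settled. The natural target is $\sigma\gg1/(md^2)$, which would match Vinogradov's method for polynomial phases, and Theorem \ref{main} falls short of this by a factor $d^6$. Our exponent comes from the number of cells in Lemma \ref{cells}. A polynomial of degree $2d$ in seven variables has $O(d^7)$ coefficients, and each has to be specified to within $K^{-O(d)}$. Fewer variables would give a smaller power, but $d^2$ is already the cost of a single variable, so it appears to be out of reach of this argument.

The appeal to Ramsey's theorem affects the implied constant but not the exponent. This is because each cell and each pattern involves only $O(J)$ of the $M_0$ primes, with an absolute implied constant.

\section{The Liouville and von Mangoldt functions}

Keep the hypotheses of Theorem \ref{main}, and write $\mathcal C:=Q^{O_{m,d}(1)}(1+\|F\|_\Lip)$. For every positive integer $x$, the sequence $n\mapsto g(xn)$ lies in $\poly(\Z,G_\bullet)$. So, uniformly in $x$,
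\begin{equation}\label{dilate}
\sum_{n\leq Y}\mu(n)F(g(xn)\Gamma)\ll\mathcal C\,Y^{1-\sigma}.
\end{equation}

As in \cite[\S6]{mobius}, the Liouville function is treated by writing $\lambda(n)=\sum_{r^2\mid n}\mu(n/r^2)$. Applying \eqref{dilate} with $x=r^2$ and $Y=N/r^2$, and summing over $r$, we obtain
\[ |\E_{n\in[N]}\lambda(n)F(g(n)\Gamma)|\ll\mathcal C\,N^{-\sigma}. \]

For the primes, let $2\leq R\leq N$, and let $\Lambda_R(n):=-\sum_{u\mid n,\,u\leq R}\mu(u)\log u$ be the truncation of the von Mangoldt function at level $R$. Then
\[ \sum_{n\leq N}(\Lambda-\Lambda_R)(n)F(g(n)\Gamma)=-\sum_{x\leq N/R}\ \sum_{R<u\leq N/x}\mu(u)(\log u)F(g(xu)\Gamma). \]
By \eqref{dilate} and partial summation, the inner sum is $O(\mathcal C(N/x)^{1-\sigma}\log N)$. Summing over $x$ gives
\[ |\E_{n\in[N]}(\Lambda-\Lambda_R)(n)F(g(n)\Gamma)|\ll\mathcal C\,R^{-\sigma}\log N. \]

\appendix
\section{Cells of polynomial maps}\label{app}

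Here we prove Lemma \ref{cells}, under the assumption \eqref{asymp}. We use the following facts from \cite[\S2, \S6 and Appendix A]{nilratner}.

\begin{enumerate}
\item[(a)] $\Gamma=\psi^{-1}(\Z^m)$. Every coset $x\Gamma$ has a representative with coordinates in $[0,1)$, and the distance from $\eps x\Gamma$ to $x\Gamma$ is at most $|\psi(\eps)|$.
\item[(b)] In coordinates, multiplication and inversion are given by polynomials of degree $O(1)$ with coefficients of size $Q^{O(1)}$. The difference $\psi_i(xy)-\psi_i(x)-\psi_i(y)$ depends only on the first $i-1$ coordinates of $x$ and $y$.
\item[(c)] A map $\Z^t\to G$ lies in $\poly(\Z^t,G_\bullet)$ if and only if its $i$th coordinate is a polynomial of degree at most $d_i$ for each $i$. These maps form a group under pointwise multiplication (Lazard--Leibman).
\end{enumerate}

Applying (c) to the filtration $(G_{\lceil j/2\rceil})_{j\geq0}$ shows that $\cP$ is a group. Let $\Gamma_L$ be the subgroup of maps which send $L$ into $\Gamma$, that is, whose coordinates are integer-valued on $L$.

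Put $\delta:=K^{-3}$, and $\|\eps\|:=\sup_B|\psi\circ\eps|$ for $\eps\in\cP$. Since $Q^{O(1)}\delta=o(1)$, it follows from (b) that when $\|\eps\|,\|\eps'\|\ll\delta$ we have
\begin{equation}\label{small}
\|\eps'\eps^{-1}\|\leq(1+o(1))\sup_B|\psi\circ\eps'-\psi\circ\eps|.
\end{equation}
In particular, on such elements $\|\cdot\|$ is subadditive and invariant under inversion, up to factors $1+o(1)$. Write
\[ \mathcal N_L(h,t):=\{\eps h\gamma:\|\eps\|\leq t,\ \gamma\in\Gamma_L\}. \]

\emph{Construction of the cells.} Choose a maximal family of \emph{centres} $h_s$ for which the sets $\mathcal N_L(h_s,\delta/100)$ are disjoint. Every $h$ lies in some $\mathcal N_L(h_s,\delta/10)$, and we let $\cell_L(h)$ be one such $s$. If $h$ and $h'$ have the same cell, then $h'\in\mathcal N_L(h,\delta)$. Together with (a), this proves (1).

To count the centres, use the coordinates on $\R^7$ given by an admissible basis of $L$. Expand polynomials in products of binomial coefficients in these coordinates. Multiply $h$ on the right by maps $\exp(p(\xi)X_i)\in\Gamma_L$, for $i=1,\dots,m$ in turn. By (b) we can arrange in this way that all coefficients of all the $\psi_i\circ h$ lie in $[0,1)$. There are at most $m(2d+1)^7$ coefficients.

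If two such reduced maps $h,h'$ have coefficients differing by at most $K^{-24d}$, then the coordinates of $h'h^{-1}$ are polynomials of degree at most $2d$ with coefficients $O(Q^{O(1)}K^{-24d})$. Hence $\|h'h^{-1}\|\ll Q^{O(1)}K^{-4d}=o(\delta)$, and the two maps cannot represent distinct centres. So the number of centres is at most $K^{24dm(2d+1)^7}\leq K^{13D}$.

We shall also use the following property:
\begin{equation}\label{doubling}
\text{if $t\ll\delta$, then $\mathcal N_L(h,t)$ meets $O(1)$ cells.}
\end{equation}
Indeed, the centre of any such cell lies in $\eps h\Gamma_L$ for some $\eps$ with $\|\eps\|\ll\delta$. By \eqref{small}, the polynomials $\psi\circ\eps$ arising from distinct centres are $\delta/200$-separated in the supremum norm on $B$. They lie in a ball of radius $O(\delta)$ in a space of dimension $O(1)$, so there are $O(1)$ of them.

\emph{Proof of} (2). Suppose that $h'=\eps h\gamma$ with $\|\eps\|\leq\delta$ and $\gamma\in\Gamma_L$. Then $\gamma\circ M\in\Gamma_{L'}$. Also $\|\eps\circ M\|\ll\delta$, because the supremum of a polynomial of bounded degree on $O(1)B$ is comparable with its supremum on $B$. Now apply \eqref{doubling}.

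\emph{Proof of} (3). If $h'$ has the same $L'$-cell as $h$, then $h'\in\mathcal N_L(h\gamma,\delta)$ for one of a fixed set of representatives $\gamma$ of $\Gamma_{L'}/\Gamma_L$. By \eqref{doubling} it suffices to show that this index is $O(q^D)$.

On the subgroup of $\cP$ where the first $i-1$ coordinates vanish, the $i$th coordinate is a homomorphism. So the index is the product over $i$ of the corresponding indices for real polynomials of degree at most $2d_i$. A polynomial of degree at most $2d$ which is integer-valued on $qL$ becomes integer-valued on $L$ when multiplied by $(2d)!\,q^{2d}$. The index is therefore at most $((2d)!\,q^{2d})^{m(2d+1)^7}\ll q^D$.

\emph{Proof of} (4). Suppose that $h'=\eps'h\gamma'=\eps''h\gamma''$, where $\|\eps'\|,\|\eps''\|\leq\delta$, $\gamma'\in\Gamma_{L'}$ and $\gamma''\in\Gamma_{L''}$. Let $\xi\in L'\cap L''\cap B$, and write $h(\xi)\Gamma=x\Gamma$ with $\psi(x)\in[0,1)^m$. Then $x^{-1}\eps'(\xi)^{-1}\eps''(\xi)x$ lies in $\Gamma$ and has coordinates $O(Q^{O(1)}\delta)=o(1)$, so it is the identity. Since $L'\cap L''$ is admissible, these points $\xi$ include a grid of side $2d+1$. Hence $\eps'=\eps''$, and so $\gamma'=\gamma''$.

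The coordinates of $\gamma'$ are thus integer-valued on both $L'$ and $L''$. In particular they have rational coefficients with respect to a basis of $L$. For each prime $p$, one of $L'$ and $L''$ has index prime to $p$, and so is $p$-adically dense in $L$. By continuity the coordinates of $\gamma'$ are $p$-integral on $L$. As this holds for every $p$, we have $\gamma'\in\Gamma_L$. Thus $h'\in\mathcal N_L(h,\delta)$, and \eqref{doubling} completes the proof.\qed

\end{document}
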